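\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clai}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\hgt}{\mathrm{ht}}

\title[Dehn functions in positive characteristic]{Dehn functions of algebraic and arithmetic groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20F69, 20G25, 20G30, 22D05}

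\begin{document}

\begin{abstract}
We show that a compactly presented linear algebraic group over a local field of positive characteristic has an at most quadratic Dehn function. We deduce the same bound for every finitely presented $S$-arithmetic group over a global function field, with no assumption on the ambient algebraic group. This extends results of Cornulier and Tessera on Abels' group.
\end{abstract}

\maketitle

\section{Introduction}

For a commutative ring $E$, let $A_4(E)$ be the group of invertible upper triangular $4\times4$ matrices over $E$ whose first and last diagonal entries are $1$. This solvable group is due to Abels \cite{Ab1}. Cornulier and Tessera \cite{CT2} proved that $A_4(K)$ has a quadratic Dehn function for every local field $K$, and that so does the discrete group $A_4(\F_p[t,t^{-1},(t-1)^{-1}])$. Their proof is a computation with elementary matrices. We show that in positive characteristic both bounds hold for every linear algebraic group, as soon as the Dehn function is finite.

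\subsection*{Algebraic groups over local fields}

Our first result is the following.

\begin{thm}\label{main}
Let $K$ be a nondiscrete locally compact field of characteristic $p>0$, and $\bG$ a linear algebraic group over $K$. If $\bG(K)$ is compactly presented, then its Dehn function is at most quadratic.
\end{thm}

A subquadratic Dehn function forces hyperbolicity. So the theorem determines the Dehn function: it is linear if $\bG(K)$ is hyperbolic, and quadratic otherwise.

In characteristic $p$, the quadratic bound was known for reductive groups, which act on buildings, for a class of metabelian groups \cite{CT1}, for Abels' groups \cite{CT2}, and for certain groups acting on horospheres in buildings \cite{Yo}. Over $\mathbf{Q}_p$, Abels \cite{Ab2} characterized compact presentability, and Cornulier and Tessera \cite{CT3} showed that it implies a \emph{cubic} bound. They obtain a quadratic bound when the zero weight part of the Killing module vanishes, and announce that it can fail otherwise. Their work rests on the correspondence between unipotent groups and Lie algebras, which is not available here.

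Papasoglu's theorem \cite{Pa} gives the following consequence.

\begin{cor}
Under the assumptions of Theorem \ref{main}, all asymptotic cones of $\bG(K)$ are simply connected.
\end{cor}

\subsection*{The role of central extensions}

Theorem \ref{main} reduces to the case of a group $U\rtimes\Z^d$ with $U$ unipotent. As in \cite{Ab2,CT3}, we amalgamate the contracted subgroups of $U$ and obtain a central extension $H$ of $U$. The new point is that, in characteristic $p$, the abstract group $H$ is locally compact, and that $H\rtimes\Z^d$ has an at most quadratic Dehn function. The underlying reason is that $K$ has finite degree over its subfield of $p$-th powers. Compact presentability then forces the kernel of $H\to U$ to be compact.

\subsection*{Arithmetic groups}

Let $k$ be a global function field, $S$ a finite nonempty set of places, and $\mathcal{O}_S$ the ring of $S$-integers.

\begin{thm}\label{arith}
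Let $\bG$ be a linear algebraic group over $k$. If $\bG(\mathcal{O}_S)$ is finitely presented, then its Dehn function is at most quadratic. In particular, all its asymptotic cones are simply connected.
\end{thm}

For solvable $\bG$, this follows quickly from Theorem \ref{main}, by means of a cocompact lattice embedding as in \cite{CT2}. In general the lattice is not cocompact. For simple $\bG$, finite presentability was characterized by Behr \cite{Be}. A polynomial bound for $|S|\ge3$ was proved by Bestvina, Eskin and Wortman \cite{BEW}, who conjectured the quadratic bound. The case of $k$-rank one is due to Young \cite{Yo}, and the reductive case is treated in a recent preprint of K\"ohl \cite{Ko}, which also covers higher filling functions. Our proof does not use these results. It adapts the method of random fillings that Leuzinger and Young \cite{LY} introduced for lattices in semisimple Lie groups. We do not address higher filling functions.

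\subsection*{Organization}

Section \ref{prel} fixes the terminology and studies unipotent groups generated by polynomial families. Theorem \ref{main} is proved in Section \ref{local}, and Theorem \ref{arith} in Section \ref{lattices}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Dehn function, regular maps}\label{prel}

The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Dehn function}

A \emph{disc at scale $C$} in a metric space is a map defined on the vertices of a triangulated disc that sends adjacent vertices to points at distance at most $C$. Its \emph{area} is the number of triangles. A compactly generated locally compact group is compactly presented if and only if, at some fixed scale, every loop in its Cayley graph bounds a disc. The Dehn function $\delta(n)$ is then the least area that suffices for all loops of length at most $n$. Up to the usual equivalence, this agrees with the definition by relators and is a quasi-isometry invariant; see \cite{CH,CT3}.

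\subsection{Regular maps}

Write $K=\F(\!(t)\!)$ and $O=\F[\![t]\!]$, with $\F$ finite. Vectors and matrices carry the sup norm, and the \emph{size} of $x$ is $\ell(x)=\log\max(1,\|x\|)$. In the group $\UT_N(K)$ of upper unitriangular matrices, the ultrametric inequality gives
\begin{equation}\label{ultra}
\ell(g_1\cdots g_m)\le N\max_i\ell(g_i).
\end{equation}
In particular, compact subsets of $\UT_N(K)$ lie in compact subgroups.

For a power $q$ of $p$, the map
\[\theta_q(y_0,\dots,y_{q-1})=\sum_{j<q}t^jy_j^q\]
is an additive bijection from the space of $q$-tuples onto $K$. Let $R$ be the smallest $K$-algebra of functions of the variables $x_1,x_2,\ldots\in K$ that contains these variables and, along with any $f$, the components of $\theta_p^{-1}\circ f$. A map $K^m\to K^n$ is \emph{regular} if its components lie in $R$.

By induction on their construction, regular maps are continuous, are stable under composition, and satisfy $\ell(f(x))\le C\ell(x)+C$. Thus they induce maps $R^m\to R^n$, which commute with substitutions $R\to R$ and evaluations $R\to K$. The inverse of $\theta_q$ is regular, so $\theta_q$ is also bijective over $R$. Moreover, for regular $f$,
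\begin{equation}\label{poly}
f(\theta_{q_1}(y^1),\dots,\theta_{q_m}(y^m))\text{ is polynomial once all $q_i$ are large.}
\end{equation}
Indeed, if a function has become polynomial, one more substitution of $\theta_p$ turns it into $\sum c_\mu y^{p\mu}$, whose image under $\theta_p^{-1}$ is $\sum\theta_p^{-1}(c_\mu)y^\mu$.

When we solve an equation over $R$, we always arrange that the solution only involves the variables occurring in the equation, by setting the others to $0$.

\begin{lem}\label{char}
\begin{enumerate}
\item For $e\ge1$, the $e$-th powers span $R$ over $K$.
\item Let $\bT$ be a split torus. For every nontrivial character, the induced map $\Z[\bT(K)]\to K$ has a field as its image. If $\chi_1,\dots,\chi_r$ are distinct characters, none divisible by $p$, then the induced map $\Z[\bT(K)]\to K^r$ is onto.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $e=qe_0$ with $q$ a power of $p$ and $e_0$ prime to $p$. Expanding $(1+cr)^e$ and letting $c\in K$ vary, we see that the span contains $r^q$ for all $r\in R$. Now use the surjectivity of $\theta_q$.

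(2) The ring generated by the $e_0$-th powers in $K$ contains $1+tO$ and $t^{-e_0}$, so it is $K$. Hence the $e$-th powers generate the field of $q$-th powers. This gives the first assertion, and the surjectivity for a single $\chi_i$. If $\chi_i$ and $\chi_j$ had the same kernel in $\Z[\bT(K)]$, they would differ by a field automorphism of $K$. Such automorphisms preserve the valuation, so $\chi_i=\chi_j$. The Chinese remainder theorem concludes.
\end{proof}

\subsection{Subgroups generated by regular maps}

Call a regular map $\varphi$ \emph{coercive} if $\ell(x)\le C\ell(\varphi(x))+C$. The second half of the next proof is a classical reduction of additive polynomials; compare \cite{DK}.

\begin{lem}\label{additive}
Let $f:K^m\to K$ be regular with $f(0)=0$. The additive subgroup of $R$ generated by $f(R^m)$ equals $g(R^r)$ for some coercive additive polynomial $g:K^r\to K$.
\end{lem}
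\begin{proof}
By (\ref{poly}) we can assume that $f$ is a polynomial. Write $f=\sum_\mu g_\mu(x^\mu)$, where the multi-indices $\mu$ are not divisible by $p$ and the $g_\mu$ are additive polynomials in one variable. By Lemma \ref{char}(2), for every $\mu$ and $c\in K$, the polynomial $g_\mu(cx^\mu)$ is an integral combination of polynomials $f(\tau_1x_1,\dots,\tau_mx_m)$ with $\tau_i\in K^\times$. By Lemma \ref{char}(1), our subgroup is therefore $\sum_\mu g_\mu(R)$.

Write it as $\sum_{i=1}^rg_i(R)$, where the $g_i$ are nonzero additive polynomials with leading terms $c_ix^{q_i}$, and $\sum q_i$ is minimal. Suppose that $\sum c_ia_i^{q_i}=0$ for some nonzero $a\in K^r$. Choose $j$ with $q_j$ maximal subject to $a_j\neq0$. Then $g_j$ can be replaced by $\sum_{a_i\ne0}g_i(a_ix^{q_j/q_i})$, which has smaller degree, a contradiction. By weighted homogeneity and compactness, it follows that $|\sum c_ix_i^{q_i}|\ge c\max|x_i|^{q_i}$. So $g(x)=\sum g_i(x_i)$ is coercive.
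\end{proof}

\begin{prop}\label{family}
Let $f_1,\dots,f_n:K^m\to\UT_N(K)$ be regular maps with $f_j(0)=1$. There is a coercive regular map $\varphi:K^M\to\UT_N(K)$ such that, for $E=R$ and for $E=K$, the subgroup generated by the sets $f_j(E^m)$ is $\varphi(E^M)$. In particular, for $E=K$ this subgroup is closed.
\end{prop}
\begin{proof}
The case $E=K$ follows from the case $E=R$ by evaluation. Multiplying the $f_j$ in independent variables, we can assume that there is a single map $f$. Let $\Gamma_f$ be the group generated by $f(R^m)$.

Take a central series of $\UT_N$ whose successive quotients are given by single matrix entries. We use descending induction on the term of this series in which $f$ takes its values. Let $\bar f$ be the corresponding entry of $f$, and apply Lemma \ref{additive} to it. We get regular maps $h$ and $\sigma$ such that $\bar f=g\circ h$, $\sigma(R^r)\subset\Gamma_f$ and $\bar\sigma=g$. Replacing them by $h-h(0)$ and $\sigma\sigma(0)^{-1}$, we can assume $h(0)=0$ and $\sigma(0)=1$. Put
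\[f'(x,y)=\sigma(x+h(y))^{-1}f(y)\sigma(x).\]
This map takes values in the next term of the series, and $f'(0,0)=1$. The subset $\sigma(R^r)\Gamma_{f'}$ of $\Gamma_f$ contains $1$ and is stable under left multiplication by the $f(y)$, which have finite order. So it is all of $\Gamma_f$.

Let $\varphi'$ be given by induction for $f'$, and set $\varphi(x,x')=\sigma(x)\varphi'(x')$. The size of $\varphi(x,x')$ controls that of $g(x)$, hence that of $x$, hence those of $\varphi'(x')$ and $x'$. So $\varphi$ is coercive.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{local}

\subsection{A cocompact solvable subgroup}\label{cocsub}

We start with a standard reduction.

\begin{lem}\label{cocompact}
The group $\bG$ contains a $K$-subgroup $\bU\rtimes\bT$, with $\bU$ split unipotent and $\bT$ a split torus, whose group of $K$-points is cocompact in $\bG(K)$.
\end{lem}
\begin{proof}
The orbits of $\bG(K)$ on the compact space of full flags of a faithful representation are locally closed \cite[\S6 and Appendix]{BZ}. So a minimal closed invariant set is an orbit, and some stabilizer is cocompact. The identity component of the Zariski closure of this stabilizer is smooth, connected and triangular. Hence it has the form $\bU_1\rtimes\bT$, with $\bU_1$ unipotent and $\bT$ split. Let $\bU$ be the maximal split subgroup of $\bU_1$. Then $\bU_1(K)/\bU(K)=(\bU_1/\bU)(K)$ is compact by \cite[VI.1]{Oe}.
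\end{proof}

Realize $\bU$ in $\UT_N$ and $\bT$ in the diagonal torus. Let $A\simeq\Z^d$ be the group of cocharacters of $\bT$, embedded in $\bT(K)$ by $\lambda\mapsto\lambda(t)$, and let $A_\R=A\otimes\R$. The torus acts on each matrix entry by a character, its \emph{weight}, viewed as a linear form on $A_\R$. Let $\Phi$ be the finite set of open half-lines spanned by the nonzero weights and their opposites. A \emph{line} always means a line $L=a\cup\{0\}\cup-a$ with $a\in\Phi$, and $A_L$ is its annihilator in $A$.

A \emph{cone} is a set $D$ of linear forms stable under sums and positive multiples. Let $\bU_D$ consist of the elements of $\bU$ whose nonzero off-diagonal entries have weights in $D$. Let $\bU^{(i)}$ consist of those whose first $i-1$ superdiagonals vanish. Matrix multiplication shows that $[\bU_D,\bU_{D'}]\subset\bU_{D+D'}$ and $[\bU,\bU^{(i)}]\subset\bU^{(i+1)}$. We use two further facts.
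\begin{itemize}
\item[(U1)] Multiplication $\bU_0\times\prod_{a\in\Phi}\bU_a\to\bU$ is an isomorphism of varieties, in any order \cite[Theorem 3.3.11]{CGP}. By uniqueness of this factorization in $\UT_N$, the factors of an element of $\bU_D$, or of $\bU^{(i)}$, stay in that subgroup.
\item[(U2)] Each $\bU_a$ has a $\bT$-stable subnormal series $\bU_a=\bV_1\supset\bV_2\supset\cdots$ whose quotients are copies of the additive group, on which $\bT$ acts by characters in $a$. This is Tits' linearization theorem \cite[Theorem B.4.3]{CGP}, applied to the quotients of a characteristic series. The quotient maps have sections as maps of varieties. In particular there is an isomorphism $y\mapsto u_a(y)$ from an affine space onto $\bU_a$, with $u_a(0)=1$.
\end{itemize}

The elements of the groups $\bU_a(K)$ are called \emph{letters}. Let $U^+$ be the group they generate, and $P=U^+\rtimes A$. The groups $\bU_a(O)$, together with a basis of $A$ and its inverse, form a compact generating set of $P$.

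\begin{lem}\label{gener}
The group $U^+$ is closed. Each of its elements of word length at most $n$ in $P$ is a product of boundedly many letters of size $O(n)$. If $\bU(K)\rtimes A$ is compactly generated, then $P$ is cocompact in it.
\end{lem}
\begin{proof}
An element of length at most $n$ is a product of letters of size $O(n)$, so it has size $O(n)$ by (\ref{ultra}). The first two assertions thus follow from Proposition \ref{family}. By (U1), $U^+$ is normal and $A$ acts trivially on $\bU(K)/U^+$. Under the last assumption this quotient is compactly generated, hence compact by (\ref{ultra}).
\end{proof}

So $P$ is quasi-isometric to $\bG(K)$. \emph{For the rest of this section, $P$ is assumed to be compactly presented.}

\subsection{Tame subgroups and Gromov's trick}\label{trick}

A cone $D$, and the group $\bU_D$, are \emph{tame} if $0\notin D$. Some element of $A$ is then positive on all weights in $D$. We identify tame cones that contain the same elements of $\Phi$, so that there are finitely many.

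For $E=K$ or $R$, let $F(E)$ be the free group on the disjoint union of the $\bU_a(E)$, with identity elements identified with the empty word. A \emph{tame relation} is a word of length at most $3|\Phi|$ whose letters lie in one tame subgroup and have product $1$. Let $H(E)$ be the quotient of $F(E)$ by the tame relations. This is Abels' multiamalgam \cite{Ab2}. It has a natural map $\pi:H(E)\to\bU(E)$. By (U1), each tame group $\bU_D(E)$ is a subgroup of $H(E)$ on which $\pi$ is injective.

An element $w$ of $F(R)$ is a \emph{generic word}. Its values $w(x)\in F(K)$ have boundedly many letters, of size $O(\ell(x)+1)$. (Obtaining uniform estimates by working over a ring of functions is an idea from \cite{CT3}.) A word has \emph{type $(m,n)$} if it has at most $m$ letters, all of size at most $n$; we always take $n\ge1$.

\begin{prop}\label{key}
The group $\hat P=H(K)\rtimes A$ has a locally compact group topology, for which the above generating set is compact and $\hat P\to P$ is continuous with compact kernel. Moreover:
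\begin{enumerate}
\item there is $m$ such that every element of $H(K)$ of length at most $n$ in $\hat P$ is represented by a word of type $(m,mn)$;
\item for every $m$ there is $m'$ such that every word of type $(m,n)$ that is trivial in $H(K)$ is freely equal to a word of type $(m',m'n)$ that is a product of conjugates of tame relations.
\end{enumerate}
\end{prop}

We first deduce the theorem. We keep track of where the fillings lie, as this is needed in Section \ref{lattices}.

Say that a letter $u\in\bU_a(K)$ is \emph{small at} $\lambda\in A$ if $\lambda^{-1}u\lambda\in\bU_a(O)$. This condition is given by linear inequalities, so it defines a convex subset of $A_\R$. A \emph{polygonal path} in $\hat P$, or in $P$, is a succession of steps of two kinds. The first goes from $h\lambda$ to $h\lambda'$ inside $hA$, along a discretized straight segment. The second is the edge from $h\lambda$ to $hu\lambda$, where $u$ is a letter that is small at $\lambda$.

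\begin{lem}\label{polygon}
Fix $m$, and let $\sigma$ be a closed polygonal path with at most $m$ steps in the $n$-ball of $\hat P$. There are balls $\mathcal{B}_D\subset A_\R$ of radius $n$, at distance $O(n)$ from $0$ and indexed by the tame cones, with the following property.

Choose any $\mu_D\in\mathcal{B}_D\cap A$, and any $\mu\in A$ with $|\mu|\le n$. Let $\Sigma\subset A_\R$ be the union of the projection of $\sigma$ and of all segments joining some $\mu_D$ to a corner of this projection or to another $\mu_{D'}$. Then $\sigma$ bounds a disc of area $O(n^2)$ in an $O(n)$-ball, whose projection stays at bounded distance from the cone over $\Sigma$ with apex $\mu$. The scale of the disc does not depend on $m$ or $n$.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_r$ be the letters of $\sigma$, used at the points $\lambda_1,\dots,\lambda_r$. They have size $O(n)$ and product $1$ in $H(K)$. Apply Proposition \ref{key}(2). Choose $\mathcal{B}_D$ so that every letter from $\bU_D(K)$ occurring in either of the two words is small at all points of $\mathcal{B}_D$.

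If $u$ is small at $\lambda$, let $\langle u,\lambda\rangle$ be the label of the polygonal path $\mu,\lambda,u\lambda,u\mu$. By inserting flat triangles with apex $\mu$, each of area $O(n^2)$, we turn $\sigma$ into a loop labelled by $\prod\langle u_j,\lambda_j\rangle$. Suppose that $u$ is small at $\lambda$ and $\lambda'$. By convexity, $\langle u,\lambda\rangle$ and $\langle u,\lambda'\rangle$ then differ by two flat triangles over $(\mu,\lambda,\lambda')$ and a strip of bounded width over $[\lambda,\lambda']$.

So we can first represent each letter $u\in\bU_a(K)$ by $\langle u,\mu_a\rangle$. It then remains to fill boundedly many tame relations. In a relation of $\bU_D(K)$, represent each letter by $\langle u,\mu_D\rangle$ instead. After free reduction, we are left with a conjugate of a relation of length at most $3|\Phi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{key}]
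We use Gromov's trick, as in \cite{CT1,CT2}. Consider a loop of length $2^m$ in $\hat P$. By Proposition \ref{key}(1), the ends of each dyadic arc of length $2^l$ are joined by a polygonal path of length $O(2^l)$ with boundedly many steps. The paths attached to an arc and to its two halves form a polygon, of area $O(4^l)$ by Lemma \ref{polygon}. The total area is $\sum_l2^{m-l}O(4^l)=O(4^m)$. Finally, $\hat P$ is quasi-isometric to $P$.
\end{proof}

The disc just obtained also has diameter $O(2^m)$. We now turn to Proposition \ref{key}.

\subsection{Nilpotency of the multiamalgam}

Fix $E=K$ or $R$, and write $H=H(E)$ and $U_D=\bU_D(E)$. For a subgroup $M$ of $H$, put $M^{(i)}=M\cap\pi^{-1}(U^{(i)})$. Let $Z=\ker\pi$ and $H_0=\pi^{-1}(U_0)$. For a line $L\supset a$, define subgroups of $H$ by
\[M_L=\langle U_a,U_{-a}\rangle,\qquad J_L=\langle U_b:b\not\subset L\rangle,\qquad H_0^L=\langle M_{L'}\cap H_0:L'\ne L\rangle.\]
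If $b\not\subset L$, the half-plane $b+L$ is tame, and so are its unions with $a$ and with $-a$. Hence $M_L$ normalizes $U_{b+L}$ in $H$. In particular $J_L$ is normal. Also, (U1) gives
\begin{equation}\label{ML}
M_L^{(i)}=(M_L\cap H_0)^{(i)}\,U_a^{(i)}\,U_{-a}^{(i)}.
\end{equation}

\begin{lem}\label{normal}
For any order on $\Phi$, we have $J_L=H_0^L\prod_{b\in\Phi}(U_b\cap J_L)$. Consequently, an element $u\in U_a$ lies in $J_L$ as soon as $\pi(u)\in\pi(J_L)$.
\end{lem}
\begin{proof}
Let $Q_i$ be generated by the $M_{L'}^{(i)}$ with $L'\ne L$, and by the two groups $U_{\pm a}^{(i)}\cap J_L$. Then $Q_1=J_L$ and $Q_N\subset H_0^L$. For tame $D$ we have $U_D^{(i)}\cap J_L\subset Q_i$. Indeed, at most one factor in (U1) comes from $L$, and the others lie in $J_L$.

Let $x\in U_b$ with $b\not\subset L$, and let $y\in M_{L'}^{(i)}$, where $L'$ is any line. If $b\subset L'$, then $[x,y]\in M_{L'}^{(i+1)}$. Otherwise $[x,y]\in U_{b+L'}^{(i+1)}\cap J_L$. In both cases $[x,y]\in Q_{i+1}$. So the $Q_i$ are normal in $J_L$, and $Q_i/Q_{i+1}$ is central in $J_L/Q_{i+1}$. By (\ref{ML}), this quotient is generated by the images of $H_0^L\cap Q_i$ and of the $U_b\cap Q_i$. The decomposition follows modulo each $Q_i$ by induction, and $Q_N$ is absorbed in $H_0^L$. The last assertion follows from uniqueness in (U1).
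\end{proof}

\begin{lem}\label{tame}
Every line $L$ contains a half-line $a$ such that $U_a\subset J_L$, both for $E=K$ and for $E=R$.
\end{lem}
\begin{proof}
First let $E=K$. We use the Bieri--Strebel theorem for locally compact groups \cite[\S8.C]{CH}. It says that if a compactly presented solvable group has the form $M\rtimes\langle s\rangle$ with $M$ open and $\langle s\rangle\simeq\Z$, then, after possibly inverting $s$, there is a compactly generated subgroup of $M$ which, for each $u\in M$, contains $s^nus^{-n}$ for all large $n$.

Apply this to $M=U^+\rtimes A_L$, with $s\in A$ generating $A/A_L$. Let $a\subset L$ be such that $s^{-1}$ contracts $U_a$. The subgroups $\pi(J_L)$ and $U_a\pi(J_L)$ are closed by Proposition \ref{family}. Since $A_L$ acts trivially on $Q=U^+/\pi(J_L)$, there is an $s$-equivariant homomorphism $M\to Q$. By (\ref{ultra}), it maps compactly generated subgroups to relatively compact ones. So for $u\in U_a$, the image of $(s^nus^{-n})_{n\ge0}$ is relatively compact in $Q$, and hence in the closed subgroup $U_a/(U_a\cap\pi(J_L))$. On that subgroup $s^{-1}$ contracts compact sets uniformly to $1$. Thus $u\in\pi(J_L)$, and Lemma \ref{normal} gives $U_a\subset J_L$.

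We now pass to $R$. Let $W(E)$ be the normal subgroup of $\bU_a(E)$ generated by the products obtained from tame relations by erasing all letters outside $\bU_a(E)$. No tame relation involves both $a$ and $-a$, so $W(E)\subset J_L$. Erasing letters defines a homomorphism $H(K)\to\bU_a(K)/W(K)$ that kills $J_L$. Hence $W(K)=\bU_a(K)$.

For each tame $D\supset a$, choose $\lambda_D\in A$ positive on the weights in $D$. After passing to multiples, all $\lambda_D$ agree on $a$. For an indeterminate $x$, conjugation by $\lambda_D(x)$ maps $\bU_D(K)$ to $\bU_D(K[x])$ and preserves tame relations. Its restriction $u\mapsto u[x]$ to $\bU_a(K)$ does not depend on $D$. Therefore $u[r]\in W(R)$ for all $u\in W(K)=\bU_a(K)$ and $r\in R$.

With the notation of (U2), it follows that the image of $W(R)\cap\bV_i(R)$ in $(\bV_i/\bV_{i+1})(R)=R$ contains all $cr^e$ with $c\in K$ and $r\in R$, for some $e\ge1$. By Lemma \ref{char}(1), this image is $R$. So $W(R)=\bU_a(R)$.
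\end{proof}

For each line choose a half-line as in Lemma \ref{tame}, and let $\Phi^+$ be the set of the opposite half-lines. Any two elements of $\Phi^+$ lie in a common tame cone.

\begin{lem}\label{nilp}
\begin{enumerate}
\item The kernel $Z$ is central, and $H$ is nilpotent of finite exponent.
\item The group $A$ acts on $H_0$ through a finite quotient.
\item The groups $U_a$ with $a\in\Phi^+$ generate $H$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $a\in\Phi^+$ span $L$. Then $H=J_LU_a$. Lemma \ref{normal}, with $a$ placed last, and uniqueness in (U1) give $H_0=H_0^L$. For $L'\ne L$, the group $M_{L'}\cap H_0$ normalizes $U_{\pm a+L'}$ and acts on it through $U_0$, so it normalizes $U_{\pm a}$. Hence $[Z,U_{\pm a}]\subset Z\cap U_{\pm a}=1$. So $Z$ is central and $H$ is nilpotent. As the letters have bounded $p$-power order, $H$ has finite $p$-power exponent.

(2) Let $\bar M_L$ be the image of $M_L\cap H_0$ in the abelianization of $H_0$. It is fixed by $A_L$. For each $L$, this abelianization equals $\sum_{L'\ne L}\bar M_{L'}$. The intersection of the groups $A_LA_{L'}$, for $L\ne L'$, has finite index in $A$; let $\lambda$ belong to it. Fix $L$. For each $L'\neq L$, the element $\lambda$ acts on $\bar M_L$ like some $\lambda_{L'}\in A_{L'}$. The operator $\prod_{L'\ne L}(\lambda_{L'}-1)$ kills the whole abelianization. So $\lambda-1$ is nilpotent on each $\bar M_L$, and some power of $\lambda$ is trivial on the abelianization. Since $H_0$ is nilpotent of finite exponent, a further power is trivial on $H_0$.

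(3) Let $a\subset L$ satisfy $U_a\subset J_L$. Choose $\lambda\in A_L$ that does not vanish on any $b\not\subset L$. By (U2), the image of $J_L$ in $H/[H,H]$ has a finite filtration by $\bT(K)$-modules, whose factors are quotients of $R$ with $\bT(K)$ acting by a character outside $L$. By Lemma \ref{char}(2), $\lambda-1$ is invertible on these factors. As $\lambda$ fixes $U_a$, the image of $U_a$ is trivial. So the remaining groups generate $H/[H,H]$, and therefore the nilpotent group $H$.
\end{proof}

\subsection{Bounded generation}

In this subsection $H=H(R)$.

\begin{prop}\label{bounded}
There are generic words $\eta_1(x),\dots,\eta_n(x)$ in one variable, with $\eta_k(0)=1$, such that each set $H[k]=\eta_k(R)\cdots\eta_n(R)$ is a normal subgroup, $H[1]=H$, and $\eta_k:R\to H[k]/H[k+1]$ is additive.
\end{prop}

Tensor products are taken over $\F_p$. For powers $q,q'$ of $p$, let $I(q,q')$ be the ideal of $R\otimes R$ generated by all $r^q\otimes1-1\otimes r^{q'}$. Call an ideal \emph{thin} if it contains a finite product of such ideals. Call a biadditive map on $R\times R$ \emph{local} if, as a map on $R\otimes R$, it vanishes on a thin ideal.

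\begin{clai}\label{thin}
If $\beta$ is local, the group generated by its values is $\sum_{j<e}\beta(R,t^j)$ for some $e$.
\end{clai}
\begin{proof}
We have $I(pq,pq')\subset I(q,q')^p$. So we can assume that $\beta$ vanishes on $I=\prod_kI(q_k,q'_k)$, where the ratios $q_k/q'_k$ are distinct. View $R\otimes R$ as an algebra over its first factor, and put $Y=1\otimes t$. Since $\theta_{q'_k}$ is onto, the quotient by $I(q_k,q'_k)$ is generated by $Y$, which is a root of $Y^{q'_k}-t^{q_k}$ there. These polynomials are pairwise coprime in $K[Y]$. By the Chinese remainder theorem, $(R\otimes R)/I$ is spanned over $R$ by the $Y^j$ with $j<\sum q'_k$.
\end{proof}

Two additive maps $\xi,\eta$ from $R$ to a Lie ring are \emph{mutually local} if $[\xi(x),\eta(y)]$ is local. The next claim is modelled on Dong's lemma in the theory of vertex algebras \cite{Ka}.

\begin{clai}\label{dong}
If $\xi,\eta,\zeta$ are pairwise mutually local and $c\in K$, then $x\mapsto[\xi(x),\eta(c)]$ and $\zeta$ are mutually local.
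\end{clai}
\begin{proof}
Consider the additive map on $R^{\otimes3}$ given by
\[[[\xi(x),\eta(y)],\zeta(z)]=[[\xi(x),\zeta(z)],\eta(y)]+[\xi(x),[\eta(y),\zeta(z)]].\]
It vanishes on $I_{12}$ and on $I_{13}I_{23}$, where $I_{ij}$ is generated by a thin ideal in the factors $i,j$. Now
\[I(q,q')_{12}+I(s,s')_{23}\supset I(qs,q's')_{13},\]
and arbitrary ideals satisfy $\prod_kI_k+\prod_lI'_l\supset\prod_{k,l}(I_k+I'_l)$. So $I_{12}+I_{23}$ contains a thin ideal $I'_{13}$ in the factors $1,3$. Our map therefore vanishes on $I_{13}I'_{13}$.
\end{proof}

For all $a\in\Phi^+$, take sections of the quotient maps in (U2) that send $0$ to $1$. Number them $\xi_1,\dots,\xi_r$, so that deeper terms of each series get larger numbers. Give the elements of $\xi_k(R)$ degree $k$, and let $H_w$ be generated by the iterated commutators of such elements of total degree at least $w$. By Lemma \ref{nilp}, $H_1=H$, and $H_w=1$ for large $w$. The $H_w$ are normal and $[H_w,H_{w'}]\subset H_{w+w'}$. So $\mathfrak{h}=\bigoplus H_w/H_{w+1}$ is a Lie ring. It is generated by the images of the maps $\bar\xi_k:R\to H_k/H_{k+1}$, which are additive.

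\begin{clai}\label{locgen}
Any two maps $\bar\xi_k,\bar\xi_l$, equal or not, are mutually local.
\end{clai}
\begin{proof}
Let $\beta(x,y)=[\bar\xi_k(x),\bar\xi_l(y)]$. Both $\xi_k$ and $\xi_l$ take values in some tame $\bU_D$. Let $\mathcal{P}\subset\bU_D(R[X,Y])$ be generated by the commutators $[\xi_k(rX),\xi_l(r'Y)]$ with $r,r'\in R$. The multiplicative monoid $R\times R$ acts on $\mathcal{P}$ by rescaling $X$ and $Y$. Evaluating at all points of $R^2$, and projecting to $H_{k+l}/H_{k+l+1}$, gives an equivariant homomorphism from $\mathcal{P}$ onto the $(R\otimes R)$-module $\mathcal{M}$ generated by $\beta$.

The off-diagonal entries of the elements of $\mathcal{P}$ are divisible by $XY$ and have bounded degree. Filter $\mathcal{P}$ by entries, and then by monomials. This gives a finite filtration of $\mathcal{M}$. Each of its factors is a subquotient of $R$, where $(r,r')$ acts as multiplication by $r^ir'^j$, for some $i,j\ge1$.

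If $i$ is not a power of $p$, choose $c\in K$ with $(1+c)^i-1-c^i\ne0$. The operator $(1+c,1)-(1,1)-(c,1)$ of the monoid ring is zero on $\mathcal{M}$. By Lemma \ref{char}(2) it is invertible on the factor, so the factor is zero. The same applies to $j$. If $i$ and $j$ are powers of $p$, the factor is killed by $I(j,i)$. Hence a thin ideal kills $\mathcal{M}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
The three claims show, by induction on $m$, that the span of the brackets of length $m$ in $\mathfrak{h}$ is the sum of the images of finitely many additive maps
\[x\mapsto[\cdots[\bar\xi_{k_1}(x),\bar\xi_{k_2}(t^{j_2})],\dots,\bar\xi_{k_m}(t^{j_m})],\]
each mutually local with all the $\bar\xi_k$. Only finitely many lengths $m$ occur. Take for the $\eta_k$ the corresponding group commutators, listed by increasing degree.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

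We first realize the multiamalgam as a quotient of a matrix group.

\begin{lem}\label{linear}
There are regular maps $f_a$ with values in some $\UT_{N'}(K)$, with $f_a(0)=1$, and a generic word $\omega$ in the entries of a matrix of $\UT_{N'}$, with the following property. For $E=R$ or $K$, let $f:F(E)\to\UT_{N'}(E)$ be the homomorphism sending $u_a(y)$ to $f_a(y)$. Then $w=\omega(f(w))$ in $H(E)$ for every $w\in F(E)$.
\end{lem}
\begin{proof}
Put $\nu(x)=\eta_1(x_1)\cdots\eta_n(x_n)$. For each $a$, we claim that there is an identity in $H(R)$ of the form
\begin{equation}\label{collect}
u_a(y)\nu(x)=\nu(\tau_y(x)),\qquad\tau_y(x)_k=x_k+h_k(y,x_1,\dots,x_{k-1}),
\end{equation}
with $h_k$ regular. Let $\nu_{<k}$ be the product of the first $k-1$ factors of $\nu$. Suppose that $h_1,\dots,h_{k-1}$ give (\ref{collect}) modulo $H[k]$. Then $\nu_{<k}(\tau_y(x))^{-1}u_a(y)\nu_{<k}(x)$ lies in $H[k]$, so it equals some $\eta_k(h_k)$ modulo $H[k+1]$. By additivity of $\eta_k$, this gives (\ref{collect}) modulo $H[k+1]$, and proves the claim. Replacing $\tau_y$ by $\tau_y\tau_0^{-1}$, we can assume that $\tau_0$ is the identity.

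Substitute $x_k=\theta_{q_k}(x'_k)$. By (\ref{poly}), if $q_n,\dots,q_1$ are chosen successively large enough, then $\tau_y$ adds to the block $x'_k$ a polynomial in the earlier blocks, with coefficients regular in $y$. Give each block a degree larger than the weighted degree of these polynomials, for all $a$. Let $e(x)$ be the column of all monomials in $x'$ of weighted degree at most the largest of these degrees, listed by decreasing degree. Then $e(\tau_y(x))=f_a(y)e(x)$, where $f_a$ is unitriangular and regular, and $f_a(0)=1$.

The map $e$ has a regular left inverse $e'$. Put $\omega(g)=\nu(e'(g\,e(0)))$. Applying (\ref{collect}) letter by letter, starting from $\nu(0)=1$, proves the lemma.
\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{key}]
Let $\mathcal{L}(E)=f(F(E))$, and let $\mathcal{N}(E)$ be the image of the kernel of $F(E)\to H(E)$. By Lemma \ref{linear}, $H(E)=\mathcal{L}(E)/\mathcal{N}(E)$.

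By Proposition \ref{family}, there is a generic word $\varphi$ such that $f\circ\varphi$ is coercive and parametrizes $\mathcal{L}(E)$. The tame relations are consequences of the multiplication laws of the tame groups, written in the coordinates of (U1). These are the values of finitely many generic words $r_D(y)$, with $r_D(0)=1$. So $\mathcal{N}(E)$ is generated by the values of the maps $f(\varphi(x)r_D(y)\varphi(x)^{-1})$. By Proposition \ref{family} again, there is a generic word $\psi$, trivial in $H(R)$, such that $f\circ\psi$ is coercive and parametrizes $\mathcal{N}(E)$.

In particular $\mathcal{L}(K)$ and $\mathcal{N}(K)$ are closed, so $H(K)$ is locally compact for the quotient topology. Generic words define continuous maps to $H(K)$ and to $\bU(K)$. Applying this to $\omega$ and its $A$-conjugates shows that $\pi$ and the action of $A$ are continuous.

Since $\hat P$ is compactly generated and $P$ is compactly presented, the kernel $Z$ is the normal closure of a compact set \cite[\S8.A]{CH}. By Lemma \ref{nilp}(1,2), it is then a compactly generated abelian group of finite exponent. So it is compact.

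(1) An element of $H(K)$ of length at most $n$ is represented by a word $w$ whose letters have size $O(n)$. By (\ref{ultra}), $f(w)$ has size $O(n)$. So $f(w)=f(\varphi(x))$ with $\ell(x)=O(n)$, and $\varphi(x)$ is the required word.

(2) A word of type $(m,n)$ is a value $w(y_0)$, with $\ell(y_0)=O(n)$, of one of finitely many generic words $w$. If it is trivial in $H(K)$, then $f(w(y_0))=f(\psi(z_0))$ with $\ell(z_0)=O(n)$. The generic words
\[w(y)\,\omega(f(w(y)))^{-1}\qquad\text{and}\qquad\omega(f(\psi(z)))\]
are trivial in $H(R)$. Write them once and for all as products of conjugates of tame relations over $R$. The product of their values at $y_0$ and $z_0$ is freely equal to $w(y_0)$, and has the required type.
\end{proof}

\section{Lattices: proof of Theorem \ref{arith}}\label{lattices}

\subsection{The ambient group and its heights}

Assume that $\Gamma=\bG(\mathcal{O}_S)$ is finitely presented. We freely pass to subgroups of finite index in $\Gamma$. Replacing $\bG$ by the identity component of the Zariski closure of $\bG(k)$, we can assume that it is smooth and connected. Put $\bG_S=\prod_{v\in S}\bG(k_v)$, and consider the open subgroup
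\[G=\bG_S^1=\Big\{g\in\bG_S:\prod_{v\in S}|\chi(g_v)|_v=1\text{ for all $k$-characters }\chi\Big\}.\]
Then $\Gamma$ is a lattice in $G$, by Conrad's theorem that Tamagawa numbers are finite \cite[Theorem 1.3.6]{Co}. It is cocompact if $\bG$ is solvable \cite[IV.1.3]{Oe}. Since $\Gamma$ is finitely generated, $G$ is compactly generated.

Over a finite extension $k'$ of $k$, the simple factors of the geometric adjoint quotient of $\bG$ are defined and split. Choose a nontrivial absolutely irreducible representation of each. This gives surjections $\phi_i:\bG_{k'}\to\bH_i\subset\SL_{N_i}$ onto split simple groups, whose common kernel is solvable. Let $S'$ be the set of places of $k'$ above $S$. For $w\in S'$ we get maps $\phi_{i,w}:G\to\bH_i(k'_w)$, under which open subgroups have Zariski dense image. We also write $\phi_i=(\phi_{i,w})_{w\in S'}$, and assume $\phi_i(\Gamma)\subset\SL_{N_i}(\mathcal{O}_{S'})$. Put
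\[\ell_i(g)=\max_{w\in S'}\log\|\phi_{i,w}(g)\|_w.\]

Matrices act on row vectors, and we omit $\phi_{i,w}$ from the notation for this action. For a subspace $W\subset k'^{N_i}$, with a basis whose exterior product is $\xi$, let
\[\deg_g(W)=-\sum_{w\in S'}\log\|\xi g\|_w-\sum_{w\notin S'}\log\|\xi\|_w,\qquad\hgt_i(g)=\max_{W\ne0}\frac{\deg_g(W)}{\dim W}.\]
These are the degrees of the subbundles, and the maximal slope, of a vector bundle of degree $0$. In particular
\begin{equation}\label{super}
\deg_g(W)+\deg_g(W')\le\deg_g(W+W')+\deg_g(W\cap W').
\end{equation}
The \emph{height} $\hgt_i$ is nonnegative, left $\Gamma$-invariant and zero on $\Gamma$. It satisfies $|\hgt_i(gh)-\hgt_i(g)|\le C\ell_i(h)$. Let $I$ be the set of indices for which $\hgt_i$ is unbounded, and let $\hgt=\max_{i\in I}\hgt_i$, with $\hgt=0$ if $I$ is empty.

\begin{lem}\label{proper}
The function $\hgt$ is proper on $\Gamma\backslash G$.
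\end{lem}
\begin{proof}
Let $\phi=(\phi_i)_i$. The group $\phi(G)$ is closed, by the result of \cite{BZ} used in Lemma \ref{cocompact}. Its subgroup $\phi(\Gamma)$ is discrete, hence is a lattice. By \cite[Theorem 1.13]{Ra}, it follows that $\Gamma\cap\ker\phi$ is a lattice in $\ker\phi$, and that $\phi(\Gamma)\backslash\phi(G)$ maps properly to the product of the spaces $\SL_{N_i}(\mathcal{O}_{S'})\backslash\prod_w\SL_{N_i}(k'_w)$. On the latter spaces the height is proper, by Mahler's criterion.

It remains to see that the lattice $\Gamma\cap\ker\phi$ is cocompact. Let $\mathbf{M}$ be the identity component of the largest smooth subgroup of the kernel of $\bG\to\prod_i\mathrm{Res}_{k'/k}\bH_i$. It is solvable, and its formation commutes with the separable extensions $k_v/k$ \cite[Lemma C.4.1]{CGP}. So $\mathbf{M}_S^1$ is open in $\ker\phi$ and contains a finite index subgroup of the lattice. It therefore has finite index, and the solvable case recalled above applies.
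\end{proof}

Embed $K=\F_p(\!(t)\!)$ in each $k_v$, $v\in S$, by sending $t$ to a uniformizer. By restriction of scalars, $\bG_S=\bG'(K)$ for a smooth connected $K$-group $\bG'$. Enlarge the subgroup given by Lemma \ref{cocompact} to a maximal split solvable subgroup $\bU\rtimes\bT'$. Let $\bT\subset\bT'$ be the subtorus whose group of cocharacters is $A=\{\lambda:\lambda(t)\in G\}$. Since $G$ is open, $\bU(K)\rtimes A$ is cocompact in $G$. By Lemma \ref{gener}, so is the group $P=U^+\rtimes A$ of \S\ref{cocsub}.

By a theorem of Borel and Tits \cite[\S C.3]{CGP}, $\bT'$ is a maximal split torus, and $\bU$ is the split unipotent radical of a minimal pseudo-parabolic subgroup containing it. Hence some cocharacter of $\bT'$ contracts $\bU$ modulo the unipotent radical of $\bG'$, which all the $\phi_i$ kill. A multiple of this cocharacter is the sum of a cocharacter $\lambda_1$ of the derived group and of one killed by the $\phi_i$. Thus
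\begin{equation}\label{contract}
\lambda_1\in A,\text{ and conjugation by $\lambda_1$ contracts every $\phi_i(U^+)$.}
\end{equation}

The group $\phi_i(A)$ is diagonalizable, with powers of $t$ as eigenvalues. So it is isomorphic to some $\Z^{d_i}$. Let $\rho_i:P\to A\to\Z^{d_i}$ be the resulting homomorphism. Comparing norms with eigenvalues gives
\begin{equation}\label{eigen}
\ell_i(g)\ge c|\rho_i(g)|\qquad(g\in P).
\end{equation}

\subsection{Nondivergence}

Fix a large integer $r_0$, and let $B_r\subset G$ be the congruence subgroup of $\bG'(K)$ modulo $t^{r_0+r}$. We take $r_0$ so large that all $\ell_i$ vanish on $B_0$. A \emph{ball} of level $r$ is a coset $bB_r\subset B_0$, with its uniform probability measure. Its \emph{children} are the balls of level $r+1$ it contains; their number is bounded.

\begin{lem}\label{good}
Fix $i$ and $w\in S'$. Let $\xi$ be a nonzero decomposable element of $\bigwedge^j(k'_w)^{N_i}$, with $0<j<N_i$. Let $h\in G$, and $f(b)=\|\xi bh\|_w$. With constants independent of $\xi$, $h$ and the ball $B$:
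\begin{enumerate}
\item $\sup_{B'}f\ge c\sup_Bf$ for every child $B'$ of $B$;
\item the probability that $f(b)\le e^{-s}\sup_Bf$, for $b\in B$, is at most $Ce^{-cs}$;
\item $\sup_{B_0}f\ge c\,\|\phi_{i,w}(h)\|_w^{c}\,\|\xi\|_w$.
\end{enumerate}
\end{lem}
\begin{proof}
The $K$-coordinates of $\xi bh$ lie in a fixed finite-dimensional space $\mathcal{V}$ of polynomial functions of $b$, invariant under left translations. For (1) and (2), we can replace $f$ by the sup norm of these coordinates.

In an analytic chart, the $B_r$ are the balls $t^rO^m$. For $e$ large, the Taylor polynomial of order $e$ at the origin is an injective linear function on $\mathcal{V}$. Hence, on $B_r$, the supremum of the remainder is at most $C|t|^r$ times that of the Taylor polynomial. After increasing $r_0$, this ratio is as small as we like. All norms on polynomials of degree at most $e$ are equivalent. After translation, this gives (1). It also gives $l$ such that every ball $B$ of level $r$ contains a ball of level $r+l$ on which $f=\sup_Bf$.

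Now descend towards a random point, $l$ levels at a time. At each stage the supremum drops by a bounded factor, and with probability at least $c$ it stops dropping for good. This proves (2).

For (3), use the Cartan decomposition $\phi_{i,w}(h)=h_1zh_2$ in $\bH_i(k'_w)$, with $h_1,h_2$ in a fixed compact set and $z$ dominant in a split maximal torus. By irreducibility, $\bH_i$ acts nontrivially on the span of $\xi\bH_i$. So this span has a nonzero dominant weight $\chi$. By Zariski density, some $\xi bh_1$ with $b\in B_0$ has a nonzero $\chi$-component. By compactness of the Grassmannian and of the range of $h_1$, we can choose $\chi$ and $b$ so that this component has norm at least $c\|\xi\|_w$. As $\bH_i$ is simple, $\chi$ is a combination of all the simple roots with positive coefficients. Hence $|\chi(z)|_w\ge c\|z\|_w^c$, and (3) follows.
\end{proof}

The next proof is the argument of Kleinbock and Margulis \cite{KM}, which is short in the ultrametric setting.

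\begin{prop}\label{nondiv}
Let $x,h\in G$ and $r\ge1$, and put $m=\max(0,\hgt_i(x)-c\ell_i(h)+Cr)$. For $b\in B_r$, the probability that $\hgt_i(xbh)>m+s$ is at most $Ce^{-cs}$.
\end{prop}
\begin{proof}
Put $\Delta_b(W)=\deg_{xbh}(W)-m\dim W$; this still satisfies (\ref{super}). For a ball $B$, define $\Delta_B(W)$ by replacing each norm $\|\xi xbh\|_w$ with its supremum over $B$. Then $\Delta_B\le\Delta_b$ for $b\in B$, and for each $W$ equality holds when $B$ is small. By Lemma \ref{good}(1,3) and the choice of $m$, we have $\Delta_{B_r}\le0$. By Lemma \ref{good}(1), passing to a child increases $\Delta_B$ by at most a constant $C_0$.

Given $b$, we build a flag $\mathcal{F}$, starting from $\{0\}$. Call $W$ \emph{available} if it is not in $\mathcal{F}$ but is comparable with all its members. Descend through the balls containing $b$, starting from $B_r$. In the ball $B$, as long as some available $W$ has $\Delta_B(W)\ge0$, add one such $W$ to $\mathcal{F}$, chosen as a function of $B$ and $\mathcal{F}$. Then pass to the child.

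When $W$ is added, $\Delta_B(W)\le C_0$, since otherwise $W$ would have prevented us from leaving the parent of $B$. At most $N_i$ subspaces are added. Apply Lemma \ref{good}(2) in the balls where the successive additions take place. Outside a set of probability $Ce^{-cs}$, it shows that every member $W$ of the final flag satisfies $0\le\Delta_b(W)\le s$. Every subspace still available at the end has $\Delta_b<0$.

Write the flag as $0=W_0\subset\dots\subset W_l$, and let $W_{l+1}$ be the whole space. For any $W$, the subspace $W_j+(W\cap W_{j+1})$ is in the flag or is available. So (\ref{super}) gives
\[\Delta_b(W\cap W_{j+1})-\Delta_b(W\cap W_j)\le\Delta_b(W_j+(W\cap W_{j+1}))-\Delta_b(W_j)\le s.\]
The left side is nonzero for at most $\dim W$ indices $j$. Summing gives $\Delta_b(W)\le s\dim W$.
\end{proof}

\subsection{Paths and discs in shells}

Let $X=G/B_0$, with base point $o$ and a $G$-invariant structure of connected locally finite graph. Define the \emph{shell}
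\[\Sh(n,\kappa)=\{go:\ d(o,go)\le\kappa n,\ \ \ell_i(g)\ge n/\kappa\text{ for all }i\in I\}.\]
It is finite and $B_0$-invariant. For $y=go$ we write $\Sh_y(n,\kappa)=g\,\Sh(n,\kappa)$. We extend $\rho_i$ to $X$, up to bounded error, by passing to a nearest point of $Po$.

The group $P$ has an eigenvector $\xi$ in each $(k'_w)^{N_i}$, and $\log\|\xi g\|_w\le C|\rho_i(go)|+C$ for all $g\in G$. So Lemma \ref{good}(2,3) gives, for $g\in G$ and random $b\in B_0$,
\begin{equation}\label{generic}
|\rho_i(bgo)|\ge c\ell_i(g)-C\quad\text{with probability at least }1-Ce^{-c\ell_i(g)}.
\end{equation}
For $i\in I$ the function $\ell_i$ is unbounded, so $d_i\ge1$. By (\ref{eigen}), there is therefore $\kappa_0$ such that $\Sh(n,\kappa_0)$ is nonempty for all large $n$.

\begin{lem}\label{shell}
For every $\kappa$ there is $\kappa'$ such that the following holds for large $n$.
\begin{enumerate}
\item If $d_i\ge2$ for all $i\in I$, then any two points of $\Sh(n,\kappa)$ are joined in $\Sh(n,\kappa')$ by a path of length at most $\kappa'n$.
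\item If $d_i\ge3$ for all $i\in I$ and $G$ is compactly presented, then every loop of length at most $\kappa n$ in $\Sh(n,\kappa)$ bounds a disc of area at most $\kappa'n^2$ in $\Sh(n,\kappa')$, at a scale independent of $n$ and $\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
Here constants may depend on $\kappa$. Call a subset of $P$, $\hat P$ or $A_\R$ \emph{remote} if it lies in an $O(n)$-ball and $|\rho_i|\ge cn$ on it for all $i\in I$. By (\ref{generic}), after translation by an element of $B_0$, the given $O(n)$ points are at bounded distance from a remote subset of $P$. By (\ref{eigen}), it suffices to find a remote path or disc.

We use general position in the following form. Consider boundedly many remote simplices in $A_\R$, of dimension at most $\min d_i-2$. Their images under $\rho_i$ span proper linear subspaces. So any ball of radius $n$, at distance $O(n)$ from $0$, contains some $\mu\in A$ such that each $\rho_i(\mu)$ is at distance at least $cn$ from these subspaces. The cones with apex $\mu$ over the simplices are then remote. Indeed, at the point $s\mu+(1-s)z$ we have both $|\rho_i|\ge scn$ and $|\rho_i|\ge cn-sCn$.

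(1) Let the points be $u\lambda$ and $u'\lambda'$. By Lemma \ref{gener}, $u^{-1}u'=u_1\cdots u_m$, with boundedly many letters of size $O(n)$. Choose successively points $\mu_j$ at which $u_j$ is small, so that the broken line $\lambda,\mu_1,\dots,\mu_m,\lambda'$ is remote. The corresponding polygonal path is as required.

(2) By Proposition \ref{key}, we can work in $\hat P$. Cut the loop into boundedly many arcs of length at most $\eps n$. Replace each arc by a polygonal path with boundedly many steps and length $O(\eps n)$. By \S\ref{trick}, this uses discs of area $O(n^2)$ and diameter $O(\eps n)$, which are remote if $\eps$ is small. Now apply Lemma \ref{polygon}. Choose the points $\mu_D$ successively so that $\Sigma$ is remote, and then $\mu$ so that the cone over $\Sigma$ is remote.
\end{proof}

We will choose points, paths and discs in shells uniformly among the finitely many admissible ones. Suppose that all the shells used to construct such a random object have centres within distance $n$ of a point $xo$. Its law is then invariant under $xB_rx^{-1}$ for some $r=O(n)$, because this group fixes all the centres. So, when computing expectations, \emph{we may replace each vertex $xho$ by $xbho$, with $b$ uniform in $B_r$}, and apply Proposition \ref{nondiv}.

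\subsection{Consequences of finite presentability}

\begin{lem}\label{push}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Every $y\in X$ is joined to $\Gamma o$ by at most $C\hgt(y)+C$ steps of length at most $C$, along which $\hgt_i\le\max(\hgt_i(y),C)$ for all $i\in I$.
\item If $d_i\ge2$ for all $i\in I$, then every loop $\sigma$ in $X$ bounds a disc at scale $C$ on which $\hgt_i\le\max(\max_\sigma\hgt_i,C)$ for all $i\in I$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a large $n$. By Proposition \ref{nondiv}, with probability $1-O(e^{-cn})$, a random point $z\in\Sh_y(n,\kappa_0)$ satisfies
\begin{equation}\label{drop}
\hgt_i(z)\le\max(\hgt_i(y)-1,n)\quad\text{for all }i\in I.
\end{equation}
Iterating, and then using Lemma \ref{proper}, gives (1).

For (2), choose such a random point for each vertex of $\sigma$, independently. For each edge of $\sigma$, with origin $y$, join the two chosen points by a random path in a shell around $y$, as provided by Lemma \ref{shell}(1). The probability that some vertex $z$ of this path violates (\ref{drop}) is $O(ne^{-cn})$. Each of these events is independent of those attached to the nonadjacent edges. By the Lov\'asz local lemma, for $n$ large we can avoid all of them.

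The new loop and $\sigma$ bound an annulus at scale $O(n)$, with no further vertices. Repeating this, we reach a loop of height at most $n$. By Lemma \ref{proper}, it is at bounded distance from $\Gamma o$. Since $\Gamma$ is finitely presented, it bounds a disc of bounded scale and height.
\end{proof}

The next proof follows a principle used by Bux and Wortman \cite{BW}: in low rank, a cycle surrounding a high point cannot be filled without passing near that point.

\begin{prop}\label{rank}
We have $d_i\ge3$ for all $i\in I$, and $G$ is compactly presented.
\end{prop}
\begin{proof}
The second assertion follows from the first and Lemma \ref{push}(2). Choose $i\in I$ with $d=d_i$ minimal, and suppose that $d\le2$. For large $n$, take $\sigma\subset A$ on which $|\rho_i|\ge n$, as follows. If $d=1$, it is a pair of points where $\rho_i$ has opposite signs. If $d=2$, it is a loop of length $O(n)$ whose image under $\rho_i$ winds once around $0$. A \emph{filling} of $\sigma$ is a path if $d=1$, and a disc if $d=2$.

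We claim that every filling at a fixed scale contains a point where $\ell_i\le C$, with $C$ independent of $n$. We can assume that it lies in $P$. Let $V$ be the subgroup $\{u\in U^+:\ell_i(u)=0\}$, and let $Y$ be the half-line spanned by $\rho_i(\lambda_1)$. (If $\rho_i(\lambda_1)=0$, then $\phi_i(U^+)$ is trivial and any half-line will do.) Adjacent vertices $u\lambda$ and $u'\lambda'$ satisfy $u^{-1}u'\in\lambda\Omega\lambda^{-1}$, for a fixed compact set $\Omega$. So by (\ref{contract}), $uV=u'V$ whenever $\rho_i(\lambda)$ is near $Y$ and far from $0$.

If $d=1$, the indicator function of $\{u\lambda:u\in V,\ \rho_i(\lambda)\in Y\}$ therefore takes equal values at adjacent vertices, outside a set $\{\ell_i\le C\}$. It separates the two points of $\sigma$. If $d=2$, shift $Y$ slightly so that it is in general position. Give an edge with origin $u\lambda$ the intersection number of its projection with $Y$ if $u\in V$, and the value $0$ otherwise. This is a $1$-cocycle outside a set $\{\ell_i\le C\}$, and its value on $\sigma$ is $\pm1$. The claim follows in both cases.

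Now take $x\in G$ with $\hgt_i(x)$ much larger than $n$. By Proposition \ref{nondiv}, there is $b\in B_1$ such that $\hgt_i\le\hgt_i(x)-cn$ on $xb\sigma$. By Lemma \ref{push}, and finite generation of $\Gamma$ if $d=1$, the cycle $xb\sigma$ has a filling at a fixed scale satisfying the same inequality. By the claim, this filling contains a point $xbg$ with $\ell_i(g)\le C$. At that point $\hgt_i\ge\hgt_i(x)-C$, which is a contradiction for $n$ large.
\end{proof}

\subsection{Random fillings}

The rest of the proof follows the strategy of \cite{LY}. For $\eps>0$, define the \emph{cost} of a path, or of a disc, as $\sum_\tau\exp(\eps\max_\tau\hgt)$, where $\tau$ runs over its edges, or its triangles.

\begin{prop}\label{random}
For some $\eps>0$, the following holds.
\begin{enumerate}
\item Two points of $\Gamma o$ at distance at most $n$ are joined in $X$ by a path of cost $O(n)$.
\item Every loop of length at most $n$ in the Cayley graph of $\Gamma$ bounds a disc in $X$, at a fixed scale, of cost $O(n^2)$.
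\end{enumerate}
\end{prop}
\begin{proof}
(2) We can assume that $n=2^m$, and write the loop as $(\gamma_j)_{j\in\Z/n\Z}$. Consider the following cellulation of a disc. Its vertices are the pairs $(j,l)$ with $0\le l\le m$ and $j\in2^l\Z/n\Z$. Its edges join $(j,l)$ to $(j+2^l,l)$ and, if $l>0$, to $(j,l-1)$. Its faces are the resulting pentagons, and one face bounded by the edge of level $m$. In each cell choose a base vertex $(j,l)$ of maximal level, and attach to the cell the shells $\Sh_{\gamma_jo}(M2^l,\kappa)$. Here $M$ is a large constant.

Map the vertices to independent random points of their shells with $\kappa=\kappa_0$. Then map each edge to a random path of length at most $\kappa_1M2^l$ in its shell with $\kappa=\kappa_1$. Finally map each face to a random disc of area at most $\kappa_2(M2^l)^2$ in its shell with $\kappa=\kappa_2$. The centres involved in one cell are within $C2^l$ of each other. So for $M$ large, the shell of parameter $\kappa$ of a boundary cell lies in the shell of parameter $4\kappa$ of the cell. By Proposition \ref{rank} and Lemma \ref{shell}, the construction is thus possible, with $\kappa_1$ and $\kappa_2$ independent of $M$.

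The law of the disc attached to a face is invariant under $\gamma_jB_r\gamma_j^{-1}$, with $r=C2^l$ and $C$ independent of $M$. Its vertices $\gamma_jho$ satisfy $\ell_i(h)\ge M2^l/\kappa_2$ for $i\in I$, and $\hgt(\gamma_j)=0$. Fix $M$ so large that the threshold in Proposition \ref{nondiv} is then $0$. For small $\eps$, the expected cost of this disc is $O(4^l)$. The expected total cost is $\sum_l2^{m-l}O(4^l)=O(n^2)$. The boundary of the whole disc follows the given loop at bounded distance, and the annulus between them has cost $O(n)$.

(1) For each of the two points $y$, and each $l\le\lceil\log_2n\rceil$, choose a random point in $\Sh_y(M2^l,\kappa_0)$. Join the points of consecutive levels, and the two points of top level, by random paths as above. The expected cost is $\sum_lO(2^l)=O(n)$.
\end{proof}

\begin{lem}\label{boot}
Let $f$ be a function from the positive integers to $[0,\infty)$, and let $d\ge1$ and $\eps>0$. Suppose that for every $n$ there are positive integers $m_j$ with $f(n)\le\sum_jf(m_j)$ and $\sum_je^{\eps m_j}\le Cn^d$. Then $f(n)=O(n^d)$.
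\end{lem}
\begin{proof}
Put $M_n=\max_{m\le n}f(m)e^{-\eps m}$. For large $n$ all $m_j$ are less than $n$, so $f(n)\le Cn^dM_{n-1}$. This shows that $M_n$ is eventually constant, and then gives the result.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{arith}]
By Lemma \ref{push}(1), each $y\in X$ is within distance $C\hgt(y)+C$ of $\Gamma o$. Replace the vertices of the paths and discs of Proposition \ref{random} by corresponding elements of $\Gamma$, keeping the given ones on the boundary.

Let $f(n)$ be the largest word length of an element $\gamma\in\Gamma$ with $d(o,\gamma o)\le n$. It is finite because $\Gamma$ is discrete. By Proposition \ref{random}(1), it satisfies the hypothesis of Lemma \ref{boot} with $d=1$. Hence $\Gamma$ is undistorted in $G$. (For simple groups this is due to Lubotzky, Mozes and Raghunathan \cite{LMR}.)

Each triangle $\tau$ of a disc from Proposition \ref{random}(2) therefore yields a relation in $\Gamma$ of length at most $C\max_\tau\hgt+C$. So the Dehn function of $\Gamma$, which is finite, satisfies the hypothesis of Lemma \ref{boot} with $d=2$. It is thus at most quadratic. The assertion on asymptotic cones follows from \cite{Pa}.
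\end{proof}

\end{document}
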